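\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\Ldim}{Ldim}
\DeclareMathOperator{\VC}{VC}
\DeclareMathOperator{\lr}{lr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Avg}{Avg}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\opt}{opt}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calZ}{\mathcal{Z}}

\begin{document}

\title{Polynomial list replicability for stable classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Bun, Livni and Moran from 2020, a class of finite Littlestone dimension $d$ has a learner whose output lies, with high probability, in a list of bounded length that depends only on the distribution of the data. Their argument gives a length that is doubly exponential in $d$, and it is known that an exponential length can be necessary.

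We prove that the length can be taken to be polynomial in the Littlestone dimension and its dual. It follows that the optimal bound in terms of $d$ alone is $2^{\Theta(d)}$. The proof applies the tree argument behind the stable regularity lemmas of Malliaris--Shelah and Terry--Wolf twice, first to the class and then to a family of its finite subsets, and concludes with the Lov\'asz local lemma.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A basic question in learning theory is how strongly the output of an algorithm must depend on the particular sample it receives. Ideally, two independent samples from one distribution would lead to the very same hypothesis. This is impossible for all but the simplest problems, but one can hope that the output is almost always one of a few hypotheses.

To be precise, let $X$ be a countable set and let $C\subseteq\{0,1\}^X$ be a non-empty class. Given a distribution $P$ on $X\times\{0,1\}$ and a function $h:X\to\{0,1\}$, let $\err_P(h)$ be the probability that $h(x)\neq b$ when $(x,b)\sim P$. Put $\opt_P:=\inf_{c\in C}\err_P(c)$, and call $P$ \emph{realisable} if $\opt_P=0$. The \emph{list replicability number} $\lr(C)$ \cite{CMY,DPVV} is the least $L$ with the following property. For all $\alpha,\delta>0$ there is a learner, taking a fixed number of independent examples, such that for every realisable $P$ some set of at most $L$ functions, each of error at most $\alpha$, contains its output with probability at least $1-\delta$. Note that $L$ may not depend on $\alpha$ or $\delta$. Chase, Moran and Yehudayoff \cite{CMY} showed that $1/\lr(C)$ is the \emph{global stability} parameter of $C$, that is, the supremum of the probabilities with which a learner can be guaranteed to return one fixed accurate hypothesis.

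Global stability was introduced by Bun, Livni and Moran \cite{BLM} as the central step in their proof that online learnable classes are privately learnable. Their result gives $\lr(C)\leq 2^{2^{O(d)}}$, where $d$ is the Littlestone dimension of $C$. The method of Ghazi, Golowich, Kumar and Manurangsi \cite{GGKM} reduces the number of candidate hypotheses to $2^{\tilde O(d^2)}$. In the other direction, Chase, Chornomaz, Moran and Yehudayoff \cite{CCMY} used a local form of the Borsuk--Ulam theorem to show that $\lr(C)$ can be exponential in $d$. Zhang \cite{Zhang} recently obtained logarithmic-product bounds for finite sign matrices, and Section 25.3 of that paper compares the known bounds in terms of $d$. As far as we know, the order of growth of $\log\lr(C)$ as a function of $d$ has remained open.

Finiteness of the Littlestone dimension is the same condition as model-theoretic stability. Malliaris and Shelah \cite{MS} for graphs, and Terry and Wolf \cite{TW} for subsets of $\mathbb{F}_p^n$, showed that under this condition the tower-type bounds in regularity lemmas become polynomial. We obtain a polynomial bound for list replicability from the same mechanism. The \emph{dual} Littlestone dimension in the statement is defined by exchanging the roles of $X$ and $C$.

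\begin{theorem}[Main result]\label{thm:main}
Let $D\geq2$. If the Littlestone dimension of $C$ and its dual are both at most $D$, then $\lr(C)\leq D^{O(1)}$.
\end{theorem}

All implied constants in this paper are absolute, and neither $X$ nor $C$ need be finite. When the two dimensions agree, as they do for the translates of a subset of an abelian group, the bound is polynomial in $d$. In general the dual dimension is at most exponential in $d$, and this settles the question raised above.

\begin{corollary}[The optimal bound is exponential]\label{cor:exp}
For $d\geq1$, the largest list replicability number of a class of Littlestone dimension at most $d$ lies between $2^d$ and $2^{O(d)}$. Equivalently, the best global stability parameter that holds for all such classes is $2^{-\Theta(d)}$.
\end{corollary}

We also obtain polynomial lists for distributions that are not realisable (Corollary \ref{cor:agnostic}).

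The idea that we take from \cite{TW}, which follows \cite{MS} on this point, is that a structure all of whose large pieces can be split contains a tall tree. Stability therefore forces some piece to be \emph{good}, meaning that it gives an almost unanimous answer to every query. In \cite{TW} the good piece is a subspace, and its cosets supply the rest of the partition. We have no group at our disposal, and instead adjoin the majority vote of each good piece to the class as a new element of higher level. This confines the learning problem to a finite set, whose size is exponential. The main new step is to run the tree argument a second time, on the family of these finite sets. The result is a set system of bounded degree, and the local lemma then replaces each exponential quantity by its logarithm.

Section \ref{sec:dimension} collects what we need about the Littlestone dimension. In Section \ref{sec:seclusion} we introduce secluded partitions and construct them for finite classes. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the corollaries in Section \ref{sec:remarks}, where we also list some open problems.

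The sample complexity of private learning in terms of $d$ was improved by Lyu \cite{Lyu}, and has recently been shown to be nearly linear by Moran and Yan \cite{MY}. That is a different parameter from ours: a private learner can afford to select among exponentially many candidates, whereas here each candidate is counted.

\section{Littlestone dimension}\label{sec:dimension}

We shall work with classes on several different domains, so let $\Omega$ be any set. We identify subsets of $\Omega$ with their indicator functions, and write $\|\cdot\|$ for the supremum norm. If $\tau$ is a binary string, then $\tau_i$ is its $i$th entry and $\tau|_i$ is its initial segment of length $i$.

\begin{definition}[Littlestone dimension]
A class $F\subseteq\{0,1\}^\Omega$ \emph{shatters a tree of height $n$} if there are points $\omega_\rho\in\Omega$, for $\rho\in\{0,1\}^{<n}$, and functions $f_\tau\in F$, for $\tau\in\{0,1\}^n$, such that $f_\tau(\omega_{\tau|_{i-1}})=\tau_i$ for all $\tau$ and $i$. The supremum of such $n$ is denoted by $\Ldim(F)$, with $\Ldim(\emptyset):=-1$. The \emph{dual class} $F^*\subseteq\{0,1\}^F$ consists of the maps $f\mapsto f(\omega)$, and the dual Littlestone dimension of $F$ is $\Ldim(F^*)$.
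\end{definition}

For the class of neighbourhoods in a graph, $\Ldim$ is one less than the tree bound of \cite{TW}.

\begin{example}[Translates]
If $A$ is a subset of an abelian group and $C$ is the class of translates of $A$, then $\Ldim(C)=\Ldim(C^*)$, since the relation $x+y\in A$ is symmetric.
\end{example}

We write $\VC(F)$ for the Vapnik--Chervonenkis dimension, which is at most $\Ldim(F)$. We shall use the following results without proof.

\begin{lemma}[Standard facts]\label{lem:facts}
Let $F\subseteq\{0,1\}^\Omega$ be non-empty, and let $d,v\geq1$.
\begin{enumerate}[(a)]
\item \cite{Lit} We have $\Ldim(F)\leq d$ if and only if there is a deterministic \emph{predictor} which guesses $f(\omega_i)$ from $\omega_1,\dots,\omega_i$ and $f(\omega_1),\dots,f(\omega_{i-1})$, and which makes at most $d$ mistakes for every $f\in F$ and every sequence of points.
\item \cite{Ass,Sau} If $\VC(F)\leq v$, then $\VC(F^*)<2^{v+1}$, and $F$ has at most $(n+1)^v$ distinct restrictions to any set of $n$ points.
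\item \cite{LLS} Suppose that $\VC(F)\leq v$. A sample of size $O((v+\log(1/\delta))/\e^2)$, or of any larger size, from a discrete distribution on $\Omega$ estimates the means of all $f\in F$ simultaneously to within $\e$ with probability at least $1-\delta$.
\end{enumerate}
\end{lemma}

Let $\conv(F)$ be the set of finite convex combinations of members of $F$, and let $\Avg_m(F)$ be the set of averages of $m$ members, with repetition allowed. Applying (c) to $F^*$, we obtain an integer $m=m(v,\e)=O(v/\e^2)$ such that
\begin{equation}\label{eq:sample}
\text{if $\VC(F^*)\leq v$, then every point of $\conv(F)$ is within $\e$ of a point of $\Avg_m(F)$.}
\end{equation}

The next two proofs encode a sequence of labels by the positions at which a predictor errs, a device due to Ben-David, P\'al and Shalev-Shwartz \cite{BPS}. The first statement is a closure property of the kind studied in \cite{ABMS}.

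\begin{lemma}[Threshold sets have small dimension]\label{lem:threshold}
Let $H\subseteq\{0,1\}^X$ satisfy $\Ldim(H^*)\leq D$, where $D\geq2$. Fix $\ell:H\to\{0,\dots,D\}$, $\Lambda>0$ and $m\geq1$. Then the family of all sets
\[
\Big\{h\in H:\ \ell(h)+\frac{\Lambda}{m}\,|\{i\leq m: h(x_i)=b_i\}|\geq t\Big\},
\]
where $x_i\in X$, $b_i\in\{0,1\}$ and $t\in\R$, has Littlestone dimension $O(mD\log(mD))$.
\end{lemma}

\begin{proof}
Suppose that the family shatters a tree of height $n$, and take a set realising a given branch. For each $i$, record $b_i$ and the positions at which the predictor for $H^*$ errs on the function $h\mapsto h(x_i)$ along that branch. The left-hand side of the defining inequality takes at most $(D+1)(m+1)$ values; record also how many of them are at least $t$. These data allow us to recover the branch one step at a time. Hence
\[
2^n\leq \big(2(n+1)^D\big)^m\big((D+1)(m+1)+1\big),
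\]
and the bound follows.
\end{proof}

The classical bound on the dual dimension is doubly exponential \cite{Bha}, which is too weak for Corollary \ref{cor:exp}. The relationship between the two dimensions is the subject of recent work of Hatami and Lalov \cite{HL}. We claim no priority for the following estimate, and prove it only to keep the paper self-contained.

\begin{proposition}[The dual dimension is at most exponential]\label{prop:dual}
If $\Ldim(C)\leq d$, where $d\geq1$, then $\Ldim(C^*)\leq2^{O(d)}$.
\end{proposition}

\begin{proof}
Suppose that $C^*$ shatters a tree of height $2^n$, where $n\geq d$. We must show that $n=O(d)$. The internal nodes of the tree are labelled by members of $C$ and its leaves by points of $X$. We walk down from the root in $2^n$ steps, indexed by the strings $\tau\in\{0,1\}^n$ in lexicographic order. At step $\tau$ we are at a node labelled $c_\tau$, and we leave it in a direction $b_\tau\in\{0,1\}$ chosen as follows.

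For each $\rho\in\{0,1\}^{<n}$, just before the first step whose index extends $\rho1$, let $x_\rho$ be the label of any leaf below the current node. At step $\tau$, all the points $x_{\tau|_{i-1}}$ with $\tau_i=1$ have therefore been defined. Choose $b_\tau$ so that $c_\tau$ differs from $b_\tau$ at these points for at least half of the indices $i$ with $\tau_i=1$.

If $\tau_i=0$, then $x_{\tau|_{i-1}}$ is defined after step $\tau$, so $c_\tau(x_{\tau|_{i-1}})=b_\tau$. Consequently, if $\tau$ has at most $n/2$ ones, the congruence
\[
\tau_i\equiv c_\tau(x_{\tau|_{i-1}})+b_\tau \pmod 2
\]
fails on a set $J$ of at most $n/4$ indices. Let $I$ be the set of positions at which the predictor for $C$ errs on $c_\tau$ along the sequence $x_{\tau|_0},\dots,x_{\tau|_{n-1}}$. From $b_\tau$, $I$ and $J$ we can recover $\tau$ one entry at a time. Thus
\[
2^{n-1}\leq2\sum_{i\leq d}\binom ni\sum_{j\leq n/4}\binom nj\leq 2\,(en/d)^d\,2^{0.82n},
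\]
which gives $n=O(d)$.
\end{proof}

\section{Seclusion and sampling}\label{sec:seclusion}

Our learner will estimate a point of $\conv(C)$ to very high precision and then round it. The rounding must have few possible outcomes near any given point. Partitions of Euclidean space with this property were called secluded in \cite{VDPRV}, and were applied to list replicability in \cite{DPVV}.

\begin{definition}[$(L,\gamma)$-secluded]
A map defined on a metric space is \emph{$(L,\gamma)$-secluded} if it takes at most $L$ values on every closed ball of radius $\gamma$. A partition is $(L,\gamma)$-secluded if the map sending each point to its part is.
\end{definition}

The exponential saving in Theorem \ref{thm:main} comes from the next lemma. The local lemma is used in a similar spirit to partition doubling metric spaces in \cite{GKL}.

\begin{lemma}[Few representatives]\label{lem:lll}
Let $\Delta\geq2$, and let $\calS$ be a family of non-empty sets of size at most $\Delta$ such that no element lies in more than $\Delta$ of them. Then one can choose $\chi(A)\in A$ for each $A\in\calS$ so that, for every $B\in\calS$, the function $\chi$ takes $O(\log\Delta)$ values on
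\[
\{A\in\calS: A\subseteq B,\ |A|\geq|B|/2\}.
\]
\end{lemma}

\begin{proof}
Let $\kappa:=2\ln\Delta+2$, and for $j\geq0$ let $\calS_j:=\{A\in\calS:2^j\leq|A|<2^{j+2}\}$. We claim that there is a set $R_j$ with $1\leq|A\cap R_j|\leq8\kappa$ for all $A\in\calS_j$.

If $2^j\leq\kappa$, take all elements. Otherwise include each element independently with probability $\kappa2^{-j}$. A given $A\in\calS_j$ is missed with probability at most $e^{-\kappa}$. Since $\E\,2^{|A\cap R_j|}\leq e^{4\kappa}$, it is hit more than $8\kappa$ times with probability at most $e^{4\kappa}2^{-8\kappa}\leq e^{-\kappa}$. Moreover, $A$ meets at most $\Delta^2$ members of $\calS$, itself included, and $e\cdot2e^{-\kappa}\cdot\Delta^2<1$. The symmetric Lov\'asz local lemma \cite[Chapter 5]{AS} therefore proves the claim for every finite subfamily of $\calS_j$. Each constraint involves finitely many elements, so the full claim follows by compactness.

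Now choose $\chi(A)\in A\cap R_j$, where $j=\lfloor\log_2|A|\rfloor$. If $A\subseteq B$ and $|A|\geq|B|/2$, then $B\in\calS_j$. This leaves at most two possibilities for $j$, and at most $16\kappa$ for $\chi(A)$.
\end{proof}

The bound on the degree is essential. If $\calS$ consists of all non-empty subsets of $B$, then $\chi$ must take at least $|B|/2$ values on the family in the lemma.

We shall apply Lemma \ref{lem:lll} to interlacing chains of sets. Looking for a plateau of the rank along such a chain is a technique from \cite{GGKM}.

\begin{lemma}[Interlacing chains give secluded maps]\label{lem:chains}
Let $M$ be a metric space, $\gamma>0$ and $\Delta\geq N\geq2$. Let $R\geq0$ and $q\geq(R+1)(\log_2N+1)$ be integers. Suppose that for each $a\in M$ and each $i\in\{0,\dots,2q\}$ we are given a non-empty set $S(a,i)$ of size at most $N$ and a number $\lambda(a,i)\in\{0,\dots,R\}$, such that the following hold.
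\begin{enumerate}[(i)]
\item No element lies in more than $\Delta$ distinct sets of the form $S(a,i)$.
\item If $a$ and $a'$ are at distance at most $2\gamma$ and $i<i'$, then $\lambda(a,i)\leq\lambda(a',i')$, and in the case of equality $S(a,i)\subseteq S(a',i')$.
\end{enumerate}
Then there is an $(O(q\log\Delta),\gamma)$-secluded map $\Phi$ on $M$ with $\Phi(a)\in\bigcup_iS(a,i)$ for all $a$.
\end{lemma}

\begin{proof}
Let $\chi$ be given by Lemma \ref{lem:lll} for the family of all the sets $S(a,i)$. Fix $a$. By (ii) with $a'=a$, the pair
\[
\big(\lambda(a,i),\lfloor\log_2|S(a,i)|\rfloor\big)
\]
is lexicographically non-decreasing in $i$. It takes at most $q$ values, so there is an even index $i=i(a)\leq2q-2$ such that it is the same at $i$ and at $i+2$. Put $\Phi(a):=\chi(S(a,i(a)+1))$.

Suppose that $a$ and $a'$ lie in one ball of radius $\gamma$ and that $i(a)=i(a')=i$. Then $\lambda(a,i)\leq\lambda(a',i+1)\leq\lambda(a,i+2)=\lambda(a,i)$, and hence
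\[
S(a,i)\subseteq S(a',i+1)\subseteq S(a,i+2).
\]
The first of these sets is at least half as large as the last. Keeping $a$ fixed, we see that there are $O(\log\Delta)$ possibilities for $\Phi(a')$. It remains to sum over the $q$ possible values of $i$.
\end{proof}

This already suffices for finite classes. The next statement should be compared with the bounds for finite matrices in \cite{Zhang}; we need only a crude version.

\begin{proposition}[Rounding in a finite class]\label{prop:finite}
Let $D,N\geq2$ and $\e\in(0,1)$. There are $L\leq(D\log_2N/\e)^{O(1)}$ and $\gamma=\gamma(D,N,\e)>0$ with the following property. If $G\subseteq\{0,1\}^X$ is non-empty, $|G|\leq N$ and $\VC(G^*)\leq D$, then there is an $(L,\gamma)$-secluded map $\Phi_G:\conv(G)\to\conv(G)$ such that $\|\Phi_G(u)-u\|\leq3\e$ for all $u$.
\end{proposition}

\begin{proof}
In the notation of \eqref{eq:sample}, put
\[
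m:=m(D,\e),\qquad q:=\lceil m\log_2N\rceil+1,\qquad \gamma:=\e/(8q),\qquad m':=m(D,\gamma).
\]
For each $u\in\conv(G)$ fix $\hat u\in\Avg_{m'}(G)$ with $\|u-\hat u\|\leq\gamma$, and for $0\leq i\leq 2q$ let
\[
S(u,i):=\{g\in\Avg_m(G):\|g-\hat u\|\leq\e+4i\gamma\}.
\]
These sets are non-empty by \eqref{eq:sample} and have size at most $N^m$. There are at most $(2q+1)N^{m'}$ of them in total. If $\|u-v\|\leq2\gamma$, then $\|\hat u-\hat v\|\leq4\gamma$, so $S(u,i)\subseteq S(v,i')$ whenever $i<i'$. Thus Lemma \ref{lem:chains} applies with $R=0$ and $\Delta=(2q+1)N^{m+m'}$. The resulting map moves each point by at most $2\e+\gamma\leq3\e$.
\end{proof}

\section{Building a partition in the absence of tall trees}\label{sec:proof}

Our aim is to remove the dependence on the size of the class from Proposition \ref{prop:finite}. This is achieved in Theorem \ref{thm:partition}, from which Theorem \ref{thm:main} follows quickly. Given $f\in\conv(C)$, we shall choose, in a secluded manner, a finite class $G$ whose convex hull comes close to $f$. We then round inside $\conv(G)$.

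We start from the good sets of \cite{MS,TW}.

\begin{definition}[$\eta$-good]
Let $0<\eta<1/2$. A finite set $V\subseteq\{0,1\}^\Omega$ with $|V|\geq2$ is \emph{$\eta$-good} if, for every $\omega\in\Omega$, all but at most $\eta|V|$ members of $V$ take the same value at $\omega$. This value is denoted by $\maj(V)(\omega)$.
\end{definition}

\begin{definition}[Hull and level]
Given $F\subseteq\{0,1\}^\Omega$, let $F_0:=F$ and
\[
F_{j+1}:=\{\maj(V):V\subseteq F_j\text{ is $\eta$-good}\}.
\]
The \emph{$\eta$-hull} of $F$ is $\overline F:=\bigcup_jF_j$. The \emph{level} of $h\in\overline F$ is $\ell(h):=\sup\{j:h\in F_j\}$.
\end{definition}

\begin{example}[Singletons]
If $F$ consists of the singletons in an infinite set, then its $\eta$-good subsets are the finite ones with at least $1/\eta$ members. Hence $F_1$ contains only the zero function, and $F_2$ is empty.
\end{example}

The effect of adjoining such majorities to a class is studied in \cite{MM,MMM}, and related notions of rank appear in \cite{GGKM,Lyu,MY}. We do not claim that the following lemma is new. Its first part is the tree argument.

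\begin{lemma}[Large sets contain good subsets]\label{lem:tree}
Let $\Ldim(F)\leq d$, where $d\geq1$, and let $0<\eta<1/(2d)$.
\begin{enumerate}[(a)]
\item Every subset of $F_j$ with more than $\eta^{-d}$ members has an $\eta$-good subset.
\item We have $\Ldim(F_j)\leq d-j$ for $j\leq d+1$. In particular, every level is at most $d$.
\item Every member of $\overline F$ is within $d\eta$ of a point of $\conv(F)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (b). Suppose that $r:=\Ldim(F_j)$ satisfies $0\leq r\leq d$, and that $F_{j+1}$ shatters a tree of height $r$. Each branch is realised by $\maj(V)$ for some $\eta$-good $V\subseteq F_j$, and hence by at least $(1-r\eta)|V|>1$ members of $V$. Place at the end of the branch a point at which two of these members differ. This produces a tree of height $r+1$ shattered by $F_j$, which is impossible. So the dimension drops at each step until the class is empty.

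For (a), let $V\subseteq F_j$ be finite with $|V|>\eta^{-d}$, and assume that it has no $\eta$-good subset. Starting with $V$ at the root, we construct sets $V_\rho$ with $|V_\rho|>\eta^{|\rho|-d}$ for all strings $\rho$ of length at most $d+1$. If $|\rho|\leq d$, then $V_\rho$ has at least two members and is not $\eta$-good. Hence there is a point $\omega_\rho$ such that both sets
\[
V_{\rho b}:=\{f\in V_\rho:f(\omega_\rho)=b\},\qquad b\in\{0,1\},
\]
have more than $\eta|V_\rho|$ members. The sets obtained at depth $d+1$ are non-empty, so $F_j$ shatters a tree of height $d+1$, contrary to (b).

Finally, $\maj(V)$ is within $\eta$ of the average of $V$. By induction, each member of $F_j$ is within $j\eta$ of a point of $\conv(F)$, which gives (c).
\end{proof}

\begin{lemma}[Few elements have nearly maximal score]\label{lem:peak}
In the setting of Lemma \ref{lem:tree}, let $u:\overline F\to\R$ be bounded, and suppose that $u(\maj(V))\geq\E_{h\in V}u(h)-1/4$ for every $j$ and every $\eta$-good $V\subseteq F_j$. Then at most $(d+1)\eta^{-d}$ elements $h\in\overline F$ satisfy
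\[
\ell(h)+u(h)\geq\sup(\ell+u)-1/2.
\]
\end{lemma}

\begin{proof}
Otherwise more than $\eta^{-d}$ of them have the same level $j$, and among these there is an $\eta$-good set $V$. The level of $\maj(V)$ is at least $j+1$. The value of $\ell+u$ at $\maj(V)$ therefore exceeds its average over $V$ by at least $3/4$, and so exceeds the supremum.
\end{proof}

As a first application, approximate minimisers of convex functions can be chosen in a Lipschitz fashion. The Lipschitz constant is very large, but it will affect only the sample size, and not the length of the list.

\begin{proposition}[Lipschitz choice of minimisers]\label{prop:select}
For all $d\geq1$ and $\beta\in(0,1)$ there is $K=K(d,\beta)$ with the following property. Let $F$ be non-empty with $\Ldim(F)\leq d$. Then to each convex $1$-Lipschitz function $\psi:\conv(F)\to\R$ one can assign a point $\sigma(\psi)\in\conv(F)$ so that
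\[
\psi(\sigma(\psi))\leq\inf\psi+\beta\qquad\text{and}\qquad\|\sigma(\psi)-\sigma(\psi')\|\leq K\|\psi-\psi'\|.
\]
\end{proposition}

\begin{proof}
Let $m:=m(2^{d+1},\beta/2)$, and regard $E:=F^m$ as a class on $\Omega\times\{1,\dots,m\}$. Running one predictor for each coordinate shows that $\Ldim(E)\leq r:=md$. Put
\[
\Lambda:=2(r+1)/\beta,\qquad \eta:=1/(4\Lambda(2r+1)),
\]
and let $\overline E$ be the $\eta$-hull of $E$. For each $h\in\overline E$ fix a point of $\conv(E)$ within $r\eta$ of $h$, namely $h$ itself if $h\in E$. Let $p(h)\in\conv(F)$ be the average of the $m$ coordinates of this point.

Given $\psi$, define
\[
s(h):=\ell(h)-\Lambda\psi(p(h)),\qquad w(h):=\max\{0,\ s(h)-\sup s+1/2\}.
\]
If $V\subseteq E_j$ is $\eta$-good, then $\|p(\maj(V))-\E_{h\in V}p(h)\|\leq(2r+1)\eta$. Since $\psi$ is convex and $1$-Lipschitz, Lemma \ref{lem:peak} applies to $u=-\Lambda\psi\circ p$. Thus $w$ is supported on at most $N:=(r+1)\eta^{-r}$ elements. In particular, $s$ attains its supremum and $\|w\|_1\geq1/2$. Set
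\[
\sigma(\psi):=\sum_hw(h)p(h)/\|w\|_1.
\]

Since $p(E)=\Avg_m(F)$, Lemma \ref{lem:facts}(b) and \eqref{eq:sample} give $\sup s\geq-\Lambda(\inf\psi+\beta/2)$. So whenever $w(h)>0$ we have
\[
\psi(p(h))\leq\inf\psi+\beta/2+(r+1/2)/\Lambda\leq\inf\psi+\beta.
\]
The first assertion follows by convexity. If $w'$ is the weight associated with $\psi'$, then $|w-w'|\leq2\Lambda\|\psi-\psi'\|$ pointwise, and so $\|w-w'\|_1\leq4N\Lambda\|\psi-\psi'\|$. The normalised weights differ in $\ell^1$ by at most $2\|w-w'\|_1/\|w\|_1$, so we may take $K=16N\Lambda$.
\end{proof}

We now fix notation for the proof of the partition theorem. Let $D\geq2$ be an integer bounding both $\Ldim(C)$ and $\Ldim(C^*)$, and let $\e\in(0,1)$. We call a quantity \emph{polynomial} if it is at most $(D/\e)^{O(1)}$. Put
\[
\Lambda:=(D+1)/\e,\qquad\eta:=2^{-D-2}/\Lambda,\qquad N:=(D+1)\eta^{-D},
\]
and note that $\log N$ is polynomial. Let $H$ be the $\eta$-hull of $C$, with level function $\ell$.

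Since $2^{D+1}D\eta<1$, Lemma \ref{lem:tree}(c) and a union bound show that on any $2^{D+1}$ points, each member of $H$ agrees with some member of $C$. In a tree of height $D+1$ shattered by $H$ or by $H^*$, we could therefore replace every member of $H$ by a member of $C$. Hence
\begin{equation}\label{eq:dims}
\Ldim(H)\leq D\qquad\text{and}\qquad\Ldim(H^*)\leq D.
\end{equation}

Let $T\subseteq\{0,1\}^H$ be the class of \emph{tests} $\{h\in H:h(x)=b\}$, where $x\in X$ and $b\in\{0,1\}$, and let $Y:=\conv(T)$. Then $\VC(T^*)\leq\VC(H)\leq D$. Also $\Ldim(T)\leq2D+1$, since we can run the predictor for $H^*$ on the assumption that $b=1$, and restart it with $b=0$ after $D+1$ mistakes. Each $y\in Y$ extends affinely to $\conv(H)$, and
\begin{equation}\label{eq:norm}
\|f-g\|=\sup_{y\in Y}\,(y(f)-y(g))\qquad\text{for all }f,g\in\conv(H).
\end{equation}
For $y\in Y$ and $\theta>0$, define the non-empty set
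\[
Z_\theta(y):=\{h\in H:\ \ell(h)+\Lambda y(h)\geq\sup\nolimits_H(\ell+\Lambda y)-\theta\}.
\]
As $\Lambda\eta\leq1/4$, Lemma \ref{lem:peak} applies to $u=\Lambda y$. This gives the first of the following two properties, and the second is immediate from the definition:
\begin{equation}\label{eq:Z}
|Z_{1/2}(y)|\leq N,\qquad\qquad Z_\theta(y)\subseteq Z_{\theta+2\Lambda\|y-z\|}(z).
\end{equation}

\begin{proposition}[Every average is close to a finite convex hull]\label{prop:localise}
There is a map $f\mapsto y_f$ from $\conv(C)$ to $Y$, with Lipschitz constant bounded in terms of $D$ and $\e$, such that each $f$ is within $\e$ of a point of $\conv(Z_{1/16}(y_f))$.
\end{proposition}

\begin{proof}
For $f\in\conv(C)$, $y\in Y$ and $h\in H$, let
\[
s_{f,y}(h):=\ell(h)+\Lambda(y(h)-y(f)),\qquad\Psi_f(y):=\sup_{h\in H}s_{f,y}(h).
\]
Since $f$ is a convex combination of members of $H$, we have $\Psi_f\geq0$. The function $\Psi_f$ is convex and $2\Lambda$-Lipschitz, and $\|\Psi_f-\Psi_{f'}\|\leq\Lambda\|f-f'\|$. Let $t:=1/(16(D+\Lambda+2))$. Applying Proposition \ref{prop:select} to the class $T$ and the functions $\Psi_f/(2\Lambda)$, with $\beta=t/(4\Lambda)$, we obtain a Lipschitz map $f\mapsto y_f$ such that
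\begin{equation}\label{eq:nearmin}
\Psi_f(y_f)\leq\inf\Psi_f+t/2.
\end{equation}

Fix $f$, and write $y:=y_f$ and $Z:=Z_{1/16}(y)$. Suppose that $\|f-g\|>\e$ for all $g\in\conv(Z)$. The convex set
\[
\{(z(f)-z(h))_{h\in Z}:z\in Y\}\subseteq\R^Z
\]
must then meet the open orthant $(\e,\infty)^Z$. Indeed, a separating hyperplane would give a point $g\in\conv(Z)$ with $z(f)-z(g)\leq\e$ for all $z\in Y$, contrary to \eqref{eq:norm}. So there is $z\in Y$ with $s_{f,z}(h)\leq D-\Lambda\e=-1$ for all $h\in Z$.

Let $y':=(1-t)y+tz$, so that $s_{f,y'}=(1-t)s_{f,y}+ts_{f,z}$. For $h\in Z$ we get $s_{f,y'}(h)\leq\Psi_f(y)-t$. For $h\notin Z$ we get
\[
s_{f,y'}(h)\leq(1-t)\Big(\Psi_f(y)-\frac1{16}\Big)+t(D+\Lambda)\leq\Psi_f(y)-t.
\]
Thus $\Psi_f(y')\leq\Psi_f(y)-t$, which contradicts \eqref{eq:nearmin}.
\end{proof}

We cannot yet use Lemma \ref{lem:chains}, because an element of $H$ may lie in infinitely many of the sets $Z_\theta(y)$. The remedy is to treat these sets as a class in their own right and to take its hull. Two sample sizes appear in the proof. The smaller one determines the number of levels, and the larger one is chosen afterwards and enters only the bound on the degree.

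\begin{proposition}[Secluded choice of containers]\label{prop:container}
There are a polynomial $L$, a number $\gamma=\gamma(D,\e)>0$, and an $(L,\gamma)$-secluded map $\Gamma$ from $Y$ to the subsets of $H$, such that
\[
Z_{1/16}(y)\subseteq\Gamma(y)\qquad\text{and}\qquad|\Gamma(y)|\leq2N\qquad\text{for all }y\in Y.
\]
\end{proposition}

\begin{proof}
For $m\geq1$, consider the following class on the domain $H$:
\[
\calZ_m:=\{Z_\theta(y):y\in\Avg_m(T),\ 0<\theta\leq1/2\}.
\]
Its members have size at most $N$. By \eqref{eq:dims} and Lemma \ref{lem:threshold}, $\Ldim(\calZ_m)=O(mD\log(mD))$.

Let $m_0:=m(D,1/(8\Lambda))$ and $R:=\max\{1,\Ldim(\calZ_{m_0})\}$, both of which are polynomial. Call the members of the $1/(4R)$-hull of $\calZ_{m_0}$ \emph{containers}. By Lemma \ref{lem:tree}, their levels are at most $R$, and each is within $1/4$ of a convex combination of sets of size at most $N$. It follows that every container has size at most $4N/3$.

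If $Z\subseteq H$ is a subset of some container, let $\lambda(Z)$ be the highest level of a container that includes $Z$. Let $S(Z)$ be the set of containers of that level which include $Z$. We claim that
\[
|S(Z)|\leq N_1:=(4R)^R.
\]
If not, then by Lemma \ref{lem:tree}(a) the set $S(Z)$ has a $1/(4R)$-good subset. Its majority is a container of higher level that still includes $Z$, which is impossible. Observe also that
\begin{equation}\label{eq:mono}
\text{if $Z'\subseteq Z$, then $\lambda(Z)\leq\lambda(Z')$, and in the case of equality $S(Z)\subseteq S(Z')$.}
\end{equation}

Now put
\[
q:=\lceil(R+1)(\log_2N_1+1)\rceil,\qquad\gamma:=1/(128\Lambda q),\qquad m_1:=m(D,\gamma).
\]
Both $q$ and $m_1$ are polynomial. For each $y\in Y$ fix $\hat y\in\Avg_{m_1}(T)$ with $\|y-\hat y\|\leq\gamma$. For $0\leq i\leq2q$, let
\[
\theta_i:=\frac14-\frac{i}{16q}\in\Big[\frac18,\frac14\Big]\qquad\text{and}\qquad Z(y,i):=Z_{\theta_i}(\hat y)\in\calZ_{m_1}.
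\]
There is $z\in\Avg_{m_0}(T)$ within $1/(8\Lambda)$ of $\hat y$, and \eqref{eq:Z} gives
\begin{equation}\label{eq:sandwich}
Z_{1/16}(y)\subseteq Z(y,i)\subseteq Z_{1/2}(z).
\end{equation}
The set on the right is a container, so we may define $S(y,i):=S(Z(y,i))$ and $\lambda(y,i):=\lambda(Z(y,i))$. We check the two hypotheses of Lemma \ref{lem:chains}, with $N_1$ in place of $N$.

For (i), fix a container $G$. If $G\in S(y,i)$, then $Z(y,i)$ is a member of $\calZ_{m_1}$ contained in $G$. By Lemma \ref{lem:facts}(b), there are at most $(2N+1)^{\VC(\calZ_{m_1})}$ such members. Since $Z(y,i)$ determines $S(y,i)$, hypothesis (i) holds with some $\Delta\geq N_1$ for which $\log\Delta$ is polynomial.

For (ii), suppose that $\|y-y'\|\leq2\gamma$ and $i<i'$. Then
\[
2\Lambda\|\hat y-\hat y'\|\leq8\Lambda\gamma=1/(16q)\leq\theta_i-\theta_{i'}.
\]
So $Z(y',i')\subseteq Z(y,i)$ by \eqref{eq:Z}, and \eqref{eq:mono} gives what we need.

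Let $\Gamma$ be the map provided by Lemma \ref{lem:chains}. It is $(O(q\log\Delta),\gamma)$-secluded. Each $\Gamma(y)$ is a container that includes some $Z(y,i)$, and hence includes $Z_{1/16}(y)$ by \eqref{eq:sandwich}.
\end{proof}

We can now prove the geometric form of the main result.

\begin{theorem}[Main theorem]\label{thm:partition}
For all $D\geq2$ and $\e\in(0,1)$ there are $L\leq(D/\e)^{O(1)}$ and $\gamma=\gamma(D,\e)>0$ such that the following holds. If $\Ldim(C)\leq D$ and $\Ldim(C^*)\leq D$, then $\conv(C)$ has an $(L,\gamma)$-secluded partition into sets of diameter at most $\e$.
\end{theorem}

\begin{proof}
After rescaling $\e$, it is enough to obtain diameter at most $10\e$. Let $G\subseteq H$ be non-empty with $|G|\leq2N$. By \eqref{eq:dims} and Proposition \ref{prop:finite}, there is an $(L_2,\gamma_2)$-secluded map $\Phi_G$ on $\conv(G)$ that moves points by at most $3\e$. Here $L_2$ is polynomial, and neither $L_2$ nor $\gamma_2$ depends on $G$. Next, apply Proposition \ref{prop:select} to the class $G$ and the functions $u\mapsto\|u-f\|$. This gives a $K(D,\e)$-Lipschitz map $\pi_G:\conv(C)\to\conv(G)$ with
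\[
\|\pi_G(f)-f\|\leq\inf_{u\in\conv(G)}\|u-f\|+\e.
\]

For $f\in\conv(C)$, define
\[
G_f:=\Gamma(y_f)\qquad\text{and}\qquad\Phi(f):=\Phi_{G_f}(\pi_{G_f}(f)).
\]
By Propositions \ref{prop:localise} and \ref{prop:container}, $f$ is within $\e$ of $\conv(G_f)$. Therefore $\|\Phi(f)-f\|\leq5\e$, and the fibres of $\Phi$ have diameter at most $10\e$.

Let $\gamma$ be sufficiently small in terms of $D$ and $\e$, and let $f$ range over a ball of radius $\gamma$. Since $f\mapsto y_f$ is Lipschitz, $G_f$ takes at most $L_1$ values, where $L_1$ is the polynomial bound from Proposition \ref{prop:container}. For each such value $G$, the points $\pi_G(f)$ lie in a ball of radius $\gamma_2$ in $\conv(G)$, so $\Phi_G(\pi_G(f))$ takes at most $L_2$ values. The fibres of $\Phi$ thus form an $(L_1L_2,\gamma)$-secluded partition.
\end{proof}

It remains to pass from a sample to a point of $\conv(C)$. For $f\in\conv(C)$, write $\psi_P(f):=\E_{(x,b)\sim P}|f(x)-b|$. This function is affine and $1$-Lipschitz, it agrees with $\err_P$ on $C$, and its infimum is $\opt_P$.

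\begin{lemma}[Learning a part]\label{lem:learn}
Let $C$, $\e$ and $L$ be as in Theorem \ref{thm:partition}, and let $\beta,\delta\in(0,1)$. For all $n$ sufficiently large in terms of $D,\e,\beta$ and $\delta$, there is a map from samples of size $n$ to $\conv(C)$ with the following property. For every distribution $P$ there is a set of at most $L$ points that contains the output with probability at least $1-\delta$, and each of these points is within $\e$ of some $f\in\conv(C)$ with $\psi_P(f)\leq\opt_P+\beta$.
\end{lemma}

\begin{proof}
Fix a representative of each part of the partition. Let $\sigma$ and $K=K(D,\beta/3)$ be given by Proposition \ref{prop:select} for the class $C$. On a sample with empirical distribution $Q$, output the representative of the part containing $\sigma(\psi_Q)$.

Let $\zeta:=\min\{\gamma/K,\beta/3\}$. We have $\|\psi_Q-\psi_P\|=\sup_{c\in C}|\err_Q(c)-\err_P(c)|$. By Lemma \ref{lem:facts}(c), this is at most $\zeta$ with probability at least $1-\delta$ once $n$ is large. For every $Q$ satisfying this bound, $\sigma(\psi_Q)$ lies in the ball of radius $\gamma$ about $\sigma(\psi_P)$, and this ball meets at most $L$ parts. Moreover,
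\[
\psi_P(\sigma(\psi_Q))\leq\inf\psi_Q+\beta/3+\zeta\leq\opt_P+\beta.
\]
The outputs arising from such $Q$ therefore form the required set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $\alpha,\delta<1$. Apply Lemma \ref{lem:learn} with $\e=1/6$ and $\beta=\alpha/3$, so that $L\leq D^{O(1)}$ does not depend on $\alpha$ or $\delta$. Round the output $g$ to a function $h:X\to\{0,1\}$, by setting $h(x)=1$ if and only if $g(x)\geq1/2$. Suppose that $g$ belongs to the set provided by the lemma, and let $f$ be a corresponding point. If $h(x)\neq b$, then $|f(x)-b|\geq1/2-1/6=1/3$. Hence
\begin{equation}\label{eq:three}
\err_P(h)\leq3\psi_P(f)\leq3\opt_P+\alpha,
\end{equation}
which equals $\alpha$ when $P$ is realisable.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We first deduce the bound in terms of the Littlestone dimension alone.

\begin{proof}[Proof of Corollary \ref{cor:exp}]
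By Proposition \ref{prop:dual}, Theorem \ref{thm:main} applies with $D=2^{O(d)}$, and this gives the upper bound. The lower bound is due to \cite{CCMY}, where it is shown that for every $m\geq2$ there is a class with $m$ members whose list replicability number is at least $m/2$. If $m=2^{d+1}-1$, then such a class has Littlestone dimension at most $d$ and list replicability number at least $2^d$. The statement about global stability follows from the theorem of \cite{CMY} quoted in the introduction.
\end{proof}

This example shows that the dual dimension cannot be omitted from Theorem \ref{thm:main}. The Littlestone dimension cannot be omitted either. The class $\{0,1\}^{\{1,\dots,d\}}$ has list replicability number at least $d$ \cite{CMY}, while its dual has only $d$ members and so has dimension at most $\log_2d$. In particular, Theorem \ref{thm:main} is best possible up to the value of the exponent.

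Inequality \eqref{eq:three} holds for every distribution, realisable or not, with a list whose length is independent of $\alpha$. If the length is allowed to depend on $\alpha$, then the factor $3$ can be removed and the hypotheses can be taken from $C$ itself.

\begin{corollary}[Polynomial lists in the agnostic setting]\label{cor:agnostic}
Let $C$ and $D$ be as in Theorem \ref{thm:main}, and let $\alpha,\delta\in(0,1)$. There is a learner with the following property. For every distribution $P$, some set of at most $(D/\alpha)^{O(1)}$ members of $C$, each of error at most $\opt_P+\alpha$, contains its output with probability at least $1-\delta$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:learn} with $\e=\beta=\alpha/5$ and failure probability $\delta/2$. By \eqref{eq:sample}, for each possible output $g$ we can fix $m=O(D/\alpha^2)$ members of $C$ whose average is within $\e$ of $g$. The learner computes $g$ and returns whichever of these $m$ functions has the least empirical error.

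If $g$ belongs to the set provided by the lemma, then one of the $m$ functions has error at most $\opt_P+3\e$. For a large enough sample, with probability at least $1-\delta/2$ the empirical error of every member of $C$ is within $\e$ of its true error. When both events occur, the function returned has error at most $\opt_P+5\e$, and it is one of at most $mL$ functions determined by $P$.
\end{proof}

We have made no attempt to optimise the exponent in Theorem \ref{thm:main}, and the argument does not determine the base of the exponential in Corollary \ref{cor:exp}. It would be interesting to know whether $\lr(C)\leq2^{(1+o(1))d}$. A related question is whether the dual Littlestone dimension in Theorem \ref{thm:main} can be replaced by the dual VC dimension. It is used in an essential way only to bound the number of levels of containers in Proposition \ref{prop:container}.

Finally, although our list is short, our sample is very large, since it depends on the constant $K$ in Proposition \ref{prop:select}. We do not know whether a list of polynomial length can be achieved with a sample of polynomial size.

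\end{document}
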